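\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\numberwithin{equation}{section}
\allowdisplaybreaks
\def\R{\mathbb{R}}
\def\T{\mathbb{T}}
\def\G{\mathcal{G}}
\def\p{\partial}
\def\e{\varepsilon}

\title[Damped KdV equation with non-decaying forcing]{Attractors and invariant measures of the weakly damped KdV equation with non-decaying forcing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the weakly damped Korteweg-de Vries equation on the real line when neither the forcing nor the initial data decay at infinity. The damping may be arbitrarily small and the forcing arbitrarily large. For forces with sufficiently many bounded derivatives, we obtain an absorbing ball in the supremum norm. For smooth forces this yields a global attractor on the line, and bounds on the periodic attractors that do not depend on the period. For spatially homogeneous Gaussian noise of Gevrey regularity, we prove global well-posedness and the existence of invariant measures. The set of all invariant measures is tight, uniformly in the period and in the strength of the noise, and its infinite-volume and zero-noise limits are invariant for the limiting equation. The proofs combine localized conservation laws with tail estimates on intervals whose length depends on the frequency.
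\end{abstract}

\maketitle

\section{Introduction}

The Korteweg-de Vries (KdV) equation describes long waves of small amplitude in a dispersive medium. In the presence of friction and of an external source it takes the form
\begin{equation}\label{kdv}
du+(u_{xxx}+uu_x+\gamma u)\,dt=f\,dt+dW,\qquad x\in\R,
\end{equation}
where $u$ is real-valued, $\gamma>0$, $f=f(x)$, and $W$ is a Wiener process. The damping is called weak because it has no smoothing effect. We consider sources that act everywhere on the line, such as quasi-periodic forces and spatially homogeneous noise.

\subsection{Motivations}

The long time behavior of \eqref{kdv} is well understood when the total energy is finite. On $\T_L=\R/L\mathbb Z$ with $W=0$, Ghidaglia \cite{Gh} constructed a global attractor, Moise and Rosa \cite{MR} proved its smoothness, and Shan \cite{Sh} recently reached the phase space $H^{-1}$. Decaying forces on $\R$ were treated by Goubet and Rosa \cite{GR}. Invariant measures were obtained by Ekren, Kukavica and Ziane \cite{EKZ} in $H^1(\R)$, and by Glatt-Holtz, Martinez and Richards \cite{GMR} on the torus.

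These results rest on integrals over the whole domain, and their bounds deteriorate as the domain grows. For a force of size one on $\T_L$, the $L^2$ estimate confines the solution to a ball of radius of order $L^{1/2}$. That ball contains solitary waves of height $L^{2/3}$. Two questions thus arise.
\begin{itemize}
\item Is the amplitude of the solutions eventually bounded independently of the size of the domain?
\item Does \eqref{kdv} have an attractor, or an invariant measure under homogeneous noise, in infinite volume?
\end{itemize}
For parabolic equations such results are classical \cite{Co,MS,EH}, and attractors are also known for damped wave equations \cite{MPS}. The proofs use either smoothing or a finite speed of propagation, and \eqref{kdv} has neither. To our knowledge both questions have been open for \eqref{kdv}.

Even without damping and forcing, non-decaying solutions are delicate. Chapouto, Killip and Vi\c san \cite{CKV} proved that bounded solutions are unique. They also pointed out the lack of robust a priori bounds: the conserved quantities are infinite and might concentrate in one place. Global solutions have been constructed for white noise \cite{KMV} and, by spectral methods, for large classes of smooth data; see \cite{KKZ} and the work of Kotani cited there. The closest result is the recent preprint \cite{Pre}, which proves global well-posedness for smooth non-decaying data by truncation, with bounds that grow in time. These works concern the unforced equation, whose flow is isospectral.

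\subsection{Main results}

Write $\p=\p_x$, $\|u\|_{W^{s,\infty}}=\max_{j\le s}\|\p^ju\|_{L^\infty(\R)}$ and $C_b^\infty=\bigcap_sW^{s,\infty}$. The \emph{local topology} is that of locally uniform convergence of all derivatives. Our first result concerns the deterministic equation.

\begin{theorem}\label{t1}
There is an absolute integer $s_0$ such that the following holds for $W=0$ and every $\gamma>0$.

{\rm (i)}. If $s\ge s_0$ is an integer and $f,u_0\in W^{s,\infty}$, then \eqref{kdv} has a unique solution $u\in L^\infty_{loc}([0,\infty);W^{3,\infty})$ with $u(0)=u_0$. It is bounded in $W^{s-3,\infty}$, and
\begin{equation}\label{abs}
\|u(t)\|_{W^{s-3,\infty}}\le C_s\quad\text{for all }t\ge T.
\end{equation}
Here $C_s$ depends only on $\gamma$, $s$ and $\|f\|_{W^{s,\infty}}$, and $T$ depends only on $\|u_0\|_{W^{s,\infty}}$.

{\rm (ii)}. If $f\in C_b^\infty$, then the solution semigroup on $C_b^\infty$ has a global attractor $\mathcal A$. That is, $\mathcal A$ is strictly invariant and bounded in $C_b^\infty$, and in the local topology it is compact and attracts all bounded sets. It is the union of all complete trajectories that are bounded in $C_b^\infty$.
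\end{theorem}

If $f$ is smooth and $L$-periodic with mean zero, the attractor of \cite{Gh} is bounded in every $H^m(\T_L)$ by \cite{MR}. It is therefore contained in $\mathcal A$ and obeys \eqref{abs}, with a constant independent of $L$.

Homogeneous Gaussian fields are in general unbounded, so the stochastic equation needs a larger phase space. Fix any $\sigma\ge5$ and set
$$
p_\eta(u)=\sup_{n\ge0,\,x\in\R}\frac{|\p^nu(x)|}{(n!)^\sigma(2+|x|+n)^{\eta(n+1)}},
$$
$$
\G=\{u\in C^\infty(\R):p_\eta(u)<\infty\ \text{for all }\eta>0\}.
$$
This is a Fr\'echet space of Gevrey functions of subpolynomial growth, on which differentiation, multiplication and translations are continuous. For $\eta'<\eta$, the weight of $p_{\eta'}$ divided by that of $p_\eta$ tends to zero as $|x|+n\to\infty$. Hence closed bounded subsets of $\G$ are compact and carry the local topology. In particular, $\G$ is a Fr\'echet-Montel space and thus Polish.

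We solve \eqref{kdv} pathwise, in the form
\begin{equation}\label{path}
u(t)=u(t_0)-\int_{t_0}^t(u_{xxx}+uu_x+\gamma u)\,dt'+\zeta(t)-\zeta(t_0).
\end{equation}
By a shift of time it is enough to work on intervals $[t_0,0]$.

\begin{theorem}\label{t2}
Let $u_0\in\G$, and let $\zeta:[t_0,0]\to\G$ be $\frac13$-H\"older continuous in every $p_\eta$.

{\rm (i)}. Equation \eqref{path} has a unique solution $u\in C([t_0,0];\G)$ with $u(t_0)=u_0$. It depends continuously on $(u_0,\zeta)\in\G\times C([t_0,0];\G)$ on every set where each of these H\"older seminorms is bounded.

{\rm (ii)}. For every $a\in(0,1)$ there are $\eta>0$ and $R_0\ge2$, depending only on $a,\gamma,\sigma$, with the following property. If $R\ge R_0$ and
\begin{equation}\label{in}
p_\eta(u_0)\le(R+|t_0|)^\eta,\qquad
p_\eta(\zeta(t)-\zeta(t'))\le(R+|t|)^\eta|t-t'|^{1/3}
\end{equation}
whenever $0\le t-t'\le1$, then for all $n\ge0$ and $x\in\R$,
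\begin{equation}\label{out}
|\p^nu(0,x)|\le(n!)^\sigma(R+|x|+n)^{a(n+1)}.
\end{equation}
In particular $p_a(u(0))\le e^R$.
\end{theorem}

Now let $\zeta=tf+W$, where $W$ is a centered Gaussian field with
$$
\mathrm E\,W(t,x)W(t',x')=\min(t,t')\int_\R\cos(\xi(x-x'))\,\nu(d\xi).
$$
Given $M\ge1$, let $\mathcal P_M$ be the set of pairs $(f,\nu)$, with $\nu$ a finite symmetric measure, such that
\begin{equation}\label{PM}
\|\p^nf\|_{L^\infty}+\Big(\int\xi^{2n}\nu(d\xi)\Big)^{1/2}\le M^{n+1}(n!)^\sigma\quad\text{for all }n\ge0 .
\end{equation}
The noise is $L$-periodic when $\nu$ is carried by $(2\pi/L)\mathbb Z$. Denote by $\mathcal I(f,\nu)$ the set of invariant probability measures of \eqref{kdv} on $\G$.

\begin{theorem}\label{t3}
Let $\gamma>0$ and $M\ge1$.

{\rm (i)}. For $(f,\nu)\in\mathcal P_M$, equation \eqref{kdv} defines a Feller Markov process on $\G$, and $\mathcal I(f,\nu)$ is not empty. It contains a translation invariant measure if $f$ is constant, and a measure carried by $L$-periodic functions if $f$ and $W$ are $L$-periodic.

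{\rm (ii)}. The union of $\mathcal I(f,\nu)$ over $\mathcal P_M$ is tight in $\G$. For each $n$ there are $C,c>0$, depending only on $n,\gamma,\sigma,M$, such that every $\mu$ in this union satisfies
\begin{equation}\label{tail}
\sup_{x\in\R}\mu\{u:|\p^nu(x)|>y\}\le Ce^{-y^c},\qquad y>0.
\end{equation}

{\rm (iii)}. Suppose $(f_k,\nu_k),(f,\nu)\in\mathcal P_M$, $f_k\to f$ pointwise and $\nu_k\to\nu$ weakly. Then every sequence $\mu_k\in\mathcal I(f_k,\nu_k)$ has a subsequence converging weakly to some $\mu\in\mathcal I(f,\nu)$. If $\nu=0$, then $\mu(\mathcal A)=1$.
\end{theorem}

Part (iii) covers the limit $L\to\infty$, the limit of vanishing noise, and both together. We do not claim that the invariant measure is unique. We have not tried to optimize $s_0$, and noise that is smooth but not Gevrey is not covered.

Let us explain the difficulty. A wave of frequency $K$ travels a distance of order $K^2$ before it is damped. Accordingly, the energy identity for $\p^mu$ on an interval contains a flux involving $\p^{m+1}u$, and no finite set of these identities is closed. We close them in three ranges of frequencies.

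First, an $L^2$ mass $\lambda^3$ can form a solitary wave of frequency $\lambda$ and speed $\lambda^2$. On an interval of length $\lambda^{5/2}$, both the flux carried by such waves and the input from the force are much smaller than the loss by damping. Second, the higher conservation laws show that little mass lies at frequencies much larger than $\lambda$, provided that one high derivative obeys a crude bound (Lemma \ref{low}). Third, we prove the crude bound by averaging each frequency $K$ over intervals of length $K^3$ and using a modified energy (Propositions \ref{pb} and \ref{pg}).

Several ingredients are known. The localized energy identity is due to Kato \cite{Ka}. The higher conservation laws were applied to \eqref{kdv} on the torus in \cite{MR,GMR}. Intervals whose length depends on the size of the solution were used by Zelik \cite{Ze} for the Navier-Stokes equations. For modified energies see, e.g., \cite{HITW}. To study limits of invariant measures we first deduce the tightness of their union from large time estimates, as Huang, Qiu and Wang \cite{HQW} do for the Landau-Lifshitz-Bloch equation.

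Section 2 contains the uniform estimates for periodic solutions. In Section 3 we let the period tend to infinity and prove Theorems \ref{t1} and \ref{t2}. Invariant measures are constructed in Section 4, and their limits are studied in Section 5.

We end with the form of the conservation laws that we need. A monomial $\p^{j_1}v\cdots\p^{j_k}v$ has \emph{degree} $k$, \emph{order} $\max j_i$ and \emph{weight} $\sum(j_i+2)$.

\begin{proposition}[\cite{MGK,KMGZ}]\label{cons}
For each $m\ge1$ there are differential polynomials $e_m=(\p^mv)^2+q_m$ and $J_m$ such that every smooth $v$ satisfies
$$
\p_te_m=\p J_m+\sum_{j=0}^m\frac{\p e_m}{\p(\p^jv)}\,\p^j(v_t+v_{xxx}+vv_x).
$$
The monomials of $q_m$ have degree at least $3$, order less than $m$ and weight $2m+4$. Those of $J_m$ have degree at least $2$ and weight $2m+6$.
\end{proposition}

\section{Uniform estimates of approximate solutions}

In this section $u$ solves \eqref{path} on $[t_0,t_1]\subset(-\infty,0]$, and $u$ and $\zeta$ are continuous with values in $C^\infty(\T_L)$. We regard them as functions on $\R$.

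\subsection{Preliminaries}

Fix $\e\in(0,\frac1{40}]$ and $N=3200$. Let $R$ be large, let $r=r(t,x)$ be either $R+|t|$ or $R+|t|+|x|$, and put
$$\lambda=r^{\e/200}.$$
Constants $C$ do not depend on $L,R,t_0,t_1,u,\zeta$, and $o(1)$ tends to zero as $R\to\infty$ with the same uniformity. The data will satisfy bounds
\begin{equation}\label{G}
|\p^nu(t_0,x)|\le G_n(t_0,x),\qquad
|\p^n\zeta(t,x)-\p^n\zeta(t',x)|\le G_n(t,x)|t-t'|^{1/3}
\end{equation}
for $0\le t-t'\le1$.

Each estimate is made at one point $(t_*,x_*)$, with parameters $\rho,T\ge1$ and $\tau\le1$ that are chosen for this point and then frozen. We write
$$
Q(x,\rho)=(x-\rho,x+\rho),\quad Q=Q(x_*,2\rho),\quad I=[\max(t_0,t_*-T),t_*].
$$
We also set $\varphi=\chi((\cdot-x_*)/\rho)$, where $\chi\in C_c^\infty(-2,2)$ is fixed, $0\le\chi\le1$, and $\chi=1$ on $[-1,1]$. If $y'+2\gamma y\le B$ on $I$ with $B\ge0$, then
\begin{equation}\label{gr}
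y(t_*)\le\frac B{2\gamma}+
\begin{cases}|y(t_0)|&\text{if }t_0\in I,\\ e^{-2\gamma T}|y(t_*-T)|&\text{otherwise.}\end{cases}
\end{equation}

Let $\mathcal L=\p_t+\p^3+\gamma$. For $b$ compactly supported in $x$, integration by parts gives
\begin{equation}\label{id}
\Big(\frac d{dt}+2\gamma\Big)\int bw\tilde w
=\int(b_t+b_{xxx})w\tilde w-3\int b_xw_x\tilde w_x+\int b(\tilde w\mathcal Lw+w\mathcal L\tilde w).
\end{equation}

To remove the roughness in time, set $\zeta(t)=\zeta(t_0)$ for $t<t_0$ and define
$$
z(t)=\frac1\tau\int_0^\tau(\zeta(t)-\zeta(t-t'))\,dt',\qquad v=u-z.
$$
Then $z(t_0)=0$, $v$ is $C^1$ in time, and
\begin{equation}\label{v}
\mathcal Lv=-uu_x+g,\qquad g=\tau^{-1}(\zeta(t)-\zeta(t-\tau))-z_{xxx}-\gamma z .
\end{equation}
By \eqref{G},
\begin{equation}\label{zg}
|\p^nz|\le\tau^{1/3}G_n,\qquad|\p^ng|\le C\tau^{-2/3}G_n+\tau^{1/3}G_{n+3}.
\end{equation}

\begin{lemma}\label{gn}
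Let $m\ge1$, $\lambda\ge1$, and suppose $\int_Dv^2\le C\lambda^3$ on an interval $D$ of length between $1$ and $2$. Let $P\ne(\p^mv)^2$ be a monomial of degree at least $2$, order at most $m$ and weight at most $2m+4$. Then for every $\delta>0$,
$$
\int_D|P|\le\delta\int_D(\p^mv)^2+C_\delta\lambda^{2m+3}.
$$
If the weight is at most $2m+2$, then also $\int_D|P|\le C\lambda^{-2}\big(\int_D(\p^mv)^2+\lambda^{2m+3}\big)$.
\end{lemma}

\begin{proof}
Define $\beta\ge\lambda$ by $\beta^{2m+3}=\lambda^{2m+3}+\int_D(\p^mv)^2$, and let $\vartheta=(\lambda/\beta)^{3/(4m)}$. For $j<m$, the Gagliardo-Nirenberg inequality gives
$$
\|\p^jv\|_{L^2(D)}\le C\vartheta\beta^{j+3/2},\qquad\|\p^jv\|_{L^\infty(D)}\le C\vartheta\beta^{j+2}.
$$
At most two factors of $P$ have order $m$, and at least one has lower order. Put the two factors of highest order in $L^2$ and the others in $L^\infty$. If $P$ has weight $k$, this gives $\int_D|P|\le C\vartheta\beta^{k-1}$. Both claims follow, the first by Young's inequality.
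\end{proof}

\subsection{Estimates of the local mass}

\begin{lemma}\label{low}
Suppose \eqref{G} holds with $G_n\le\lambda^{1/100}$ for $n\le2N+3$. Suppose also that for all $t\in[t_0,t_1]$ and $x\in\R$,
\begin{gather}
\int_{Q(x,\lambda^{5/2})}u^2\le\lambda^3,\label{mass}\\
|\p^{2N}u(t,x)|\le r^{\e(2N+1)},\label{crude}
\end{gather}
where $\lambda$ and $r$ are evaluated at $(t,x)$. If $R$ is large, depending only on $\gamma$ and $\e$, then \eqref{mass} holds with $\lambda^3/2$ on the right, and
\begin{equation}\label{c10}
|\p^ju(t,x)|\le r^{\e/10},\qquad 0\le j\le10.
\end{equation}
\end{lemma}

\begin{proof}
At a point $(t_*,x_*)$ take $T=r^{1/2}$ and $\tau=\lambda^{-1/8}$. The radius $\rho$ will be at most $\lambda^{800}\le r^{1/10}$, so $r$ and $\lambda$ vary by a factor $1+o(1)$ on $I\times Q$. We use the same letters for their values at $(t_*,x_*)$. With $g_1=g-zz_x$, equation \eqref{v} becomes
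\begin{equation}\label{v1}
v_t+v_{xxx}+vv_x=-\gamma v-(zv)_x+g_1 .
\end{equation}
By \eqref{zg}, on $I\times Q$ we have $|\p^nz|=o(1)$ for $n\le2N+3$ and $|\p^ng_1|\le\lambda^{1/8}$ for $n\le2N$.

\emph{Step 1: the higher conservation laws.} For $N\le m\le2N$ let
$$
D_m=\lambda^{800(m-N+1)+2N+3},\qquad X_m=\sup_{t,x}D_m^{-1}\int_{Q(x,\lambda^{800})}(\p^mu)^2 .
$$
These suprema are finite because $u$ is smooth and periodic, and $X_{2N}\le2$ by \eqref{crude}. We claim that $X_m\le C(1+X_{m+1})$ for $N\le m<2N$.

Take $\rho=\lambda^{800}$ and put
$$y=\int\varphi\, e_m(v),\qquad Y_m=\int_Q(\p^mv)^2,\qquad Z_m=\rho\lambda^{2m+3}.$$
Divide $Q$ into intervals of length between $1$ and $2$. By \eqref{mass}, Lemma \ref{gn} applies on each of them. Summing, we get
\begin{equation}\label{coer}
\Big|y-\int\varphi(\p^mv)^2\Big|\le\delta Y_m+C_\delta Z_m .
\end{equation}
By Proposition \ref{cons} and \eqref{v1}, $y'$ is a sum of four terms.

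The flux is $-\int\varphi'J_m$. Each monomial of $J_m$ carries at most $2m+2$ derivatives, so integration by parts lowers its order to at most $m+1$. All derivatives of $\varphi$ are $O(\rho^{-1})$. By Lemma \ref{gn} with $m+1$ in place of $m$, the flux is at most $C\rho^{-1}(Y_{m+1}+Z_{m+1})$.

The damping contributes $-2\gamma y$ and integrals of monomials of $q_m$. The latter are at most $\delta Y_m+C_\delta Z_m$.

The term $(zv)_x$ produces $z\,\p e_m$, together with derivatives of $z$ multiplied by monomials of degree at least $2$, order at most $m$ and weight at most $2m+4$. We integrate the first of these by parts. The total contribution is $o(1)(Y_m+Z_m)$.

The term $g_1$ produces $2\p^mv\,\p^mg_1$, together with derivatives of $g_1$ multiplied by monomials of degree at least $2$ and weight at most $2m+2$. Its contribution is at most
$$C\lambda^{1/8}(\rho Y_m)^{1/2}+C\lambda^{1/8-2}(Y_m+Z_m)=o(1)(Y_m+Z_m).$$

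On $I$ we have $Y_m\le C(1+X_m)D_m$, $Z_m\le D_m$ and $D_{m+1}=\rho D_m$. Hence
$$
y'+2\gamma y\le\big((C\delta+o(1))X_m+C_\delta(1+X_{m+1})\big)D_m .
$$
Moreover $|y|\le C(1+X_m)D_m$ on $I$, and $|y(t_0)|\le CD_m$ by \eqref{G} if $t_0\in I$. We apply \eqref{gr} and \eqref{coer} and take the supremum over $(t_*,x_*)$. This gives
$$X_m\le(C\delta+o(1))X_m+C_\delta(1+X_{m+1}).$$
The claim follows by choosing $\delta$ small and then $R$ large.

\emph{Step 2: interpolation.} Since $X_N\le C$ and $800=N/4$, the integral of $(\p^Nu)^2$ over $Q(x,\lambda^{800})$ is at most $C\lambda^{3+9N/4}$. From now on take $\rho=\lambda^{5/2}$. Interpolation with \eqref{mass} gives, for $t\in I$ and $j\le10$,
\begin{equation}\label{int}
\int_Q(\p^ju)^2\le C\lambda^{3+9j/4},\qquad\sup_Q|\p^ju|\le C\lambda^{\frac32+\frac98(j+\frac12)} .
\end{equation}
This proves \eqref{c10}, because $r^{\e/10}=\lambda^{20}$. The same bounds hold for $v$.

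\emph{Step 3: the mass.} Let $y=\int\varphi v^2$. By \eqref{id} and \eqref{v1},
$$
y'+2\gamma y=\int\Big(\varphi'''v^2-3\varphi'v_x^2+\tfrac23\varphi'v^3+(\varphi'z-\varphi z_x)v^2+2\varphi vg_1\Big).
$$
By \eqref{int}, the first three terms are at most $C\lambda^{21/4-5/2}=C\lambda^{11/4}$. The fourth is $o(1)\lambda^3$, and the last is at most $C\lambda^{23/8}$. Also $y\le C\lambda^3$ on $I$, and $y(t_0)\le C\lambda^{5/2+1/50}$ if $t_0\in I$. Therefore $y(t_*)=o(1)\lambda^3$ by \eqref{gr}. Since $\int_Qz^2\le C\lambda^{5/2}$, the lemma follows.
\end{proof}

\subsection{Tail estimates for bounded forces}

In this subsection $\e=1/40$, $r=R+|t|$ and $\zeta=tf$. Let $s_0=2N+3$ and $\eta_0=\e/20000$, so that $r^{\eta_0}=\lambda^{1/100}$.

\begin{proposition}\label{pb}
Let $s\ge s_0$, and let $R$ be large depending only on $\gamma$ and $s$. If
$$\|f\|_{W^{s,\infty}}\le R^{\eta_0},\qquad\|u(t_0)\|_{W^{s,\infty}}\le(R+|t_0|)^{\eta_0},$$
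then $\|u(t)\|_{W^{s-3,\infty}}\le(R+|t|)^s$ on $[t_0,t_1]$.
\end{proposition}

\begin{proof}
For dyadic $K$, let $P_{\le K}$ be the usual smooth Fourier cut-off, with symbol $1$ on $|\xi|\le K$ and $0$ on $|\xi|\ge2K$. Let $P_K=P_{\le K}-P_{\le K/2}$, and define
$$
\|w\|_K^2=\sup_xK^{-3}\int_{Q(x,K^3)}w^2,\qquad\Lambda=r^\e,\qquad A_K=\Lambda^{s-5}K^{-s}.
$$
The norm $\|\cdot\|_K$ is translation invariant, so $\|k*w\|_K\le\|k\|_{L^1}\|w\|_K$. The norms for $K$ and $2K$ are uniformly equivalent. We shall prove \eqref{mass} together with
\begin{equation}\label{bk}
\|P_Ku(t)\|_K\le A_K\quad\text{for all dyadic }K\ge1 .
\end{equation}
Both hold at $t_0$ with a factor $o(1)$, and the suprema of the corresponding ratios are continuous in $t$. It thus suffices to assume both on $[t_0,t_1]$ and to improve them by a factor $\frac12$.

The Cauchy-Schwarz inequality on unit intervals and \eqref{bk} give $\|P_Ku\|_{L^\infty}\le CK^2A_K$. Using this above frequency $\Lambda$ and \eqref{mass} below it, we get
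$$
\|\p^ju\|_{L^\infty}\le C\Lambda^{j+1/2}\lambda^{3/2}+C\Lambda^{j-3}\le\Lambda^{j+1},\qquad j\le s-3 .
$$
This contains both \eqref{crude} and the conclusion of the proposition. Lemma \ref{low} now improves \eqref{mass} and gives $\|u\|_{W^{10,\infty}}\le\Lambda^{1/10}$. If $K\le\Lambda$, it follows that
$$\|P_Ku\|_K\le C\Lambda^{1/10}K^{-10}=o(1)A_K.$$

Suppose $K>\Lambda(t_*)$. Take $\rho=K^3$, $T=r(t_*)^{1/2}$ and $A=A_K(t_*)$. On $I$ we have $A_K\le CA$ and $\|u\|_{W^{10,\infty}}\le CK^{1/10}$. Put
$$h=P_Ku,\qquad U=P_{\le K/16}u,\qquad\tilde u=(P_{\le4K}-P_{\le K/8})u .$$
Then $\|\tilde u\|_K\le CA$ and
\begin{equation}\label{para}
P_K(u^2)=P_K\big(2U\tilde u+(u-U)^2\big),\qquad\|u-U\|_{L^\infty}^2\le CK^2A\cdot K^{-9}.
\end{equation}
Let $k$ be the kernel of $\p P_K$ and let $\tilde h=-(xk)*u$. The kernel $xk$ is uniformly bounded in $L^1$, with spectrum in $K/2\le|\xi|\le2K$. We expand $U$ to first order inside $k*(U\tilde u)$ and use $\int x^2|k|\le C/K$. This gives
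$$
\mathcal Lh=-Uh_x-U_x\tilde h+F,
$$
where
$$
\|F\|_K\le C\big(K^{-1}\|U_{xx}\|_{L^\infty}A+K^{-6}A+\|P_Kf\|_{L^\infty}\big)=o(1)A .
$$
Let $w=\p^{-1}h$ and $\tilde w=\p^{-1}\tilde h$, defined by Fourier multipliers. Then
$$\|w\|_K+\|\tilde w\|_K\le CA/K,\qquad\|\tilde h\|_K\le CA,\qquad\|h_x\|_K\le CKA.$$
The decomposition \eqref{para} also holds with $P_K$ replaced by convolution with $xk$. Hence $\|\mathcal Lw\|_K+\|\mathcal L\tilde w\|_K\le CK^{1/10}A$. Finally, $\|U_t\|_{L^\infty}\le CK^{1/5}$ by the equation.

Consider the modified energy
$$
y=\rho^{-1}\int\varphi\Big(h^2+\tfrac13U(w^2-2w\tilde w)\Big).
$$
It differs from $\rho^{-1}\int\varphi h^2$ by $o(1)A^2$. We apply \eqref{id} with $b=\varphi$ and with $b=\varphi U/3$. The terms $\pm\varphi U_x(h^2-2h\tilde h)$ cancel, and we are left with
\begin{align*}
y'+2\gamma y&=\rho^{-1}\int\big(\varphi'''h^2-3\varphi'h_x^2+2\varphi'Uh\tilde h+2\varphi hF\big)+O(K^{-4/5})A^2\\
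&=o(1)A^2 .
\end{align*}
Here we used $|\varphi'|\le CK^{-3}$. We have $|y|\le CA^2$ on $I$, and $|y(t_0)|=o(1)A^2$ if $t_0\in I$. By \eqref{gr}, $y(t_*)\le o(1)A^2$. As $x_*$ is arbitrary, this improves \eqref{bk}.
\end{proof}

\subsection{Tail estimates for slowly growing forces}

In this subsection $r=R+|t|+|x|$.

\begin{proposition}\label{pg}
For every $a\in(0,1)$ there is $\eta>0$ such that the following holds for $R$ large, with $\eta$ and the lower bound on $R$ depending only on $a,\gamma,\sigma$. Let $\bar n\ge\max(L,2N+3)$ be an integer. Suppose \eqref{G} holds with
$$G_n=(n!)^\sigma(r+n)^{\eta(n+1)},$$
where the bound on $u(t_0)$ is required only for $n\le\bar n$. Then
$$|\p^nu(t,x)|\le(n!)^\sigma(r+n)^{a(n+1)}\quad\text{for all }n<\bar n,\ t\in[t_0,t_1],\ x\in\R.$$
\end{proposition}

\begin{proof}
Let $\e=a/(8\sigma)$ and $j_0=\max(2N+3,\lceil4/\e\rceil)$. Choose $\eta$ with $\eta(j_0+1)<\e/20000$. Then $G_j\le\lambda^{1/100}$ for $j\le j_0$ and large $R$. For $n\ge11$ define
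$$
r_n=r+n^{8(\sigma-1)},\qquad\kappa_n=n^{\sigma-1}r_n^\e,\qquad A_n=n!\,\kappa_n^{n-5}.
$$
Since $\sigma\ge5$ and $\e\le1/40$,
\begin{equation}\label{sc}
n\le\kappa_n^{1/4},\qquad n\le r_n^{1/32},\qquad\kappa_n^6\le r_n .
\end{equation}
We shall prove \eqref{mass} together with
\begin{equation}\label{bn}
\kappa_n^{-3}\int_{Q(x,\kappa_n^3)}(\p^nu)^2\le A_n^2\qquad\text{for all }t,x\text{ and }11\le n\le\bar n .
\end{equation}
Both hold at $t_0$ with a factor $o(1)$; see \eqref{Gj} below. As before, we assume both on $[t_0,t_1]$ and improve them. All constants and terms $o(1)$ are uniform in $n$ and $\bar n$.

\emph{Step 1: consequences of \eqref{bn}.} Fix $11\le n\le\bar n$ and $(t_*,x_*)$. Let $\kappa$ and $A$ be the values of $\kappa_n$ and $A_n$ at this point, and take $\rho=\kappa^3$, $T=r_n^{1/2}$ and $\tau=\kappa^{-1}$. For $t\in I$ write
$$\|w\|^2=\rho^{-1}\int_Qw^2,\qquad|w|_\infty=\sup_Q|w|.$$
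By \eqref{sc}, $r_n$ varies by a factor $1+O(r_n^{-1/2})$ on $I\times Q$. Also $\kappa_{n+1}\le(1+C/n)\kappa_n$. Thus $\kappa_j\le(1+C/n)\kappa$ on $I\times Q$ for all $11\le j\le n+1$. Covering $Q$ by the intervals in \eqref{bn} with overlap at most two, we find
\begin{equation}\label{l2}
\|\p^ju\|\le Cj!\,\kappa^{j-5},\qquad11\le j\le\min(n+1,\bar n).
\end{equation}
The inequality $|w|_\infty^2\le\|w\|^2+2\rho\|w\|\|w_x\|$ then gives
\begin{equation}\label{li}
|\p^ju|_\infty\le Cj!\,\kappa^{j-2},\qquad11\le j\le\min(n,\bar n-1).
\end{equation}
The case $j=n=2N$ implies \eqref{crude}. So Lemma \ref{low} improves \eqref{mass} and gives $|\p^ju|_\infty\le C\kappa^{1/10}$ for $j\le10$. Consequently \eqref{l2} also holds for $6\le j\le10$, and
\begin{equation}\label{li2}
|\p^ju|_\infty\le Cj!\,\kappa^{j-19/10},\qquad2\le j\le n-1 .
\end{equation}

The conclusion of the proposition follows from \eqref{c10} and from \eqref{li} with $j=n$. Indeed,
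$$n!\,\kappa_n^n\le e^{\sigma n}(n!)^\sigma(r+n)^{(a-a/\sigma)n},$$
and $Ce^{\sigma n}\le R^{a(n+1)/\sigma}$ for large $R$. It remains to improve \eqref{bn}.

\emph{Step 2: the forcing.} On $I\times Q$ we have
\begin{equation}\label{Gj}
G_j\le C\kappa^{1/100}\quad(j\le j_0),\qquad G_j\le Cj!\,\kappa^{j-10}\quad(11\le j\le n+3).
\end{equation}
The first bound is clear, and it implies the second for $j\le j_0$. For $j_0<j\le n+3$ we use $(j!)^{\sigma-1}\le Cn^{(\sigma-1)j}$ and $(r+j)^{\eta(j+1)}\le r_n^{\e j/2}$. With \eqref{sc} these give
$$G_j\le Cj!\,\kappa^jr_n^{-\e j/2}\le Cj!\,\kappa^jr_n^{-2}\le Cj!\,\kappa^{j-12}.$$
By \eqref{zg} and \eqref{Gj},
\begin{align*}
|\p^jz|_\infty&\le C\kappa^{-3/10}\quad(j\le10),&|\p^jz|_\infty&\le Cj!\,\kappa^{j-10}\quad(11\le j\le n+1),\\
|\p^jg|_\infty&\le C\kappa^{7/10}\quad(j\le10),&|\p^jg|_\infty&\le Cj!\,\kappa^{j-6}\quad(11\le j\le n).
\end{align*}
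Hence $v$ obeys the bounds of Step 1, and $|v_t|_\infty\le C\kappa^{7/10}$ by \eqref{v}.

\emph{Step 3: the modified energy.} Let $w=\p^{n-1}v$ and $h=w_x$. Then $\|w\|\le CA/(n\kappa)$ and $\|h\|\le CA$. If $n<\bar n$, then also $\|h_x\|\le Cn\kappa A$. By \eqref{v},
$$
\mathcal Lh=-uh_x-(n+1)u_xh+F,
$$
where
$$
F=\p^ng-u\,\p^{n+1}z-(n+1)u_x\p^nz-\frac12\sum_{j=2}^{n-1}\binom{n+1}j\p^ju\,\p^{n+1-j}u .
$$
In each term of the sum, the factor of higher order has order at least $6$. We bound it by \eqref{l2} and the other factor by \eqref{li2}. Each term then has norm at most $Cn\kappa^{-9/10}A$. By Step 2 and \eqref{sc} we obtain $\|F\|\le C\kappa^{-2/5}A$. The same computation for $\p^{n-1}(uu_x)$, whose leading term is $u\,\p^nu$, gives $\|\mathcal Lw\|\le C\kappa^{1/10}A$.

Suppose first that $n<\bar n$, and let
$$
y=\rho^{-1}\int\varphi\Big(h^2-\frac{2n+1}3vw^2\Big).
$$
It differs from $\rho^{-1}\int\varphi h^2$ by $o(1)A^2$. By \eqref{id} and $u-v=z$,
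\begin{align*}
\rho(y'+2\gamma y)={}&\int\Big(\varphi'''h^2-3\varphi'h_x^2+\varphi'\big(u+(2n+1)v\big)h^2\Big)\\
&+\int\Big(2\varphi hF-(2n+1)\varphi z_xh^2\Big)\\
&-\frac{2n+1}3\int\Big(\big(\varphi v_t+(\varphi v)_{xxx}\big)w^2+2\varphi vw\,\mathcal Lw\Big).
\end{align*}
After division by $\rho A^2$, the three lines are bounded by $Cn^2\kappa^{-1}$, $C(\kappa^{-2/5}+n\kappa^{-3/10})$ and $C\kappa^{-4/5}$, respectively. By \eqref{sc},
\begin{equation}\label{yn}
y'+2\gamma y\le C\kappa^{-1/20}A^2 .
\end{equation}

If $n=\bar n$, then $\rho\ge n\ge L$. We replace $\varphi$ by the indicator function of an interval which lies between $Q(x_*,\rho)$ and $Q$ and whose length is a multiple of $L$. By periodicity, the identity above holds without the terms containing derivatives of $\varphi$. In particular $h_x$ does not appear, and \eqref{yn} remains true.

In both cases $|y|\le CA^2$ on $I$, and $|y(t_0)|=o(1)A^2$ by \eqref{Gj} if $t_0\in I$. So \eqref{gr} gives $y(t_*)\le o(1)A^2$. Since $|\p^nz|_\infty=o(1)A$, this improves \eqref{bn}.
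\end{proof}

\section{Existence and uniqueness of solutions}

\subsection{Uniqueness}

\begin{lemma}\label{uniq}
Two solutions of \eqref{path} on $[t_0,0]$ with the same initial value and the same $\zeta$ coincide if both are bounded in $W^{3,\infty}$, or if both are bounded in $\G$.
\end{lemma}

\begin{proof}
Let $h$ be their difference and $b$ their mean, so that $\mathcal Lh=-(bh)_x$. For large $d$ set $\psi(x)=1/\cosh(x/d)$ and $y=\|\psi h\|_{L^2}^2$. Identity \eqref{id} extends to the weight $\psi^2$ and gives
$$
y'\le\frac Cd\|(\psi h)_x\|_{L^2}^2+C\int(1+|b|+|b_x|)\psi^2h^2 .
$$
Splitting the Fourier transform of $\psi h$ at $|\xi|=d^{1/2}$, we get for every $n\ge1$
\begin{equation}\label{un}
y'\le C\int(1+|b|+|b_x|)\psi^2h^2+Cd^{-n}\|\p^n(\psi h)\|_{L^2}^2,
\end{equation}
with $C$ independent of $n$ and $d$. In the first case, $n=2$ gives $y'\le Cy+C/d$. Since $y(t_0)=0$, Gronwall's lemma shows that $y\to0$ as $d\to\infty$, and thus $h=0$.

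In the second case take $\theta=1/(8\sigma)$ and $n=\lfloor d^\theta\rfloor$. We have $|b|+|b_x|\le Cd^{\theta/2}$ for $|x|\le d^2$. The region $|x|>d^2$ contributes at most $Ce^{-d}$ to the first integral in \eqref{un}. By Cauchy's estimates, $|\p^j\psi|\le Cj!\,\psi$. The Leibniz rule and the bound on $p_{1/8}(h)$ then give
$$
|\p^n(\psi h)|\le C(n+1)(n!)^\sigma(2+|x|+n)^{(n+1)/8}\psi .
$$
Since $n^\sigma\le d^{1/8}$, for large $d$ we obtain
$$\|\p^n(\psi h)\|_{L^2}\le C(n+1)d^{1/2}n^{\sigma n}(Cdn)^{(n+1)/8}\le d^{n/3}.$$
Thus $y'\le Cd^{\theta/2}y+C\exp(-d^\theta)$, and again $y\to0$ as $d\to\infty$.
\end{proof}

\subsection{Passage to the limit of approximate solutions}

Let $\chi_0$ be a cut-off of Gevrey class $2$, supported in $(-\frac12,\frac12)$ and equal to one near zero. For $L\ge1$ let $\Pi_Lw$ be the $L$-periodic extension of $\chi_0(\cdot/L)w$ from $[-L/2,L/2]$. The Leibniz rule and the monotonicity of the weights in $|x|$ give, uniformly in $L$,
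\begin{equation}\label{per}
\|\Pi_Lw\|_{W^{s,\infty}}\le C\|w\|_{W^{s,\infty}},\qquad p_{2\eta}(\Pi_Lw)\le C_\eta\, p_\eta(w).
\end{equation}
For smooth periodic data, $u-\zeta$ solves a KdV equation with lower order terms whose coefficients are smooth in $x$ and continuous in $t$. The classical energy method \cite{BS,Ka} gives a local smooth solution, which continues as long as its $H^3(\T_L)$ norm stays bounded. The approximate solutions below are therefore global by Propositions \ref{pb} and \ref{pg}.

\medskip
\noindent{\bf Proof of Theorem \ref{t1}.}
(i). We place the initial time at $t_0<0$ and estimate the solution at time zero. Mollify $\Pi_Lu_0$ and $\Pi_Lf$ at scale $1/L$, and let $u^L$ be the corresponding periodic solution. For large $L$ the constant $C$ in \eqref{per} can be taken independent of $s$. Proposition \ref{pb} applies once $R$ is large in terms of $\gamma,s,\|f\|_{W^{s,\infty}}$ and
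\begin{equation}\label{RT}
R+|t_0|\ge(C\|u_0\|_{W^{s,\infty}})^{1/\eta_0}.
\end{equation}
Then $u^L$ is bounded in $W^{s-3,\infty}$ and $u^L_t$ is bounded in $W^{s-6,\infty}$, uniformly in $L$. By the Arzel\`a-Ascoli theorem, a subsequence converges locally, with $s-4$ derivatives, to a solution $u$ with $\|u(0)\|_{W^{s-3,\infty}}\le R^s$. It is unique by Lemma \ref{uniq}.

Condition \eqref{RT} holds for all $t_0$ if $R$ is large in terms of $u_0$, which gives boundedness in time. It holds for all $R$ if $|t_0|$ is large in terms of $u_0$, which gives \eqref{abs}.

(ii). Let $\mathcal A$ be the union of the complete trajectories that are bounded in $C_b^\infty$. It is strictly invariant by uniqueness, and it satisfies \eqref{abs} for every $s\ge s_0$. A family of solutions that is bounded in $C_b^\infty$ is precompact in the local topology, locally uniformly in time, and its limits are solutions. Hence $\mathcal A$ is compact.

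Let $u_k$ be solutions with initial values in a bounded set, and let $t_k\to\infty$. By \eqref{abs}, a subsequence of $u_k(t_k+\cdot)$ converges to a bounded complete trajectory. So $\mathcal A$ is not empty and attracts bounded sets. \qed

\medskip
\noindent{\bf Proof of Theorem \ref{t2}.}
Let $u^L$ be the periodic solution with data $\Pi_Lu_0$ and $\Pi_L\zeta$. Given $a$, let $4\eta$ be the exponent of Proposition \ref{pg}. By \eqref{per}, condition \eqref{in} implies the hypothesis of that proposition for all $L$ and $\bar n$, provided $R^\eta\ge C_\eta$. Hence for $R\ge R_0$,
\begin{equation}\label{uL}
|\p^nu^L(t,x)|\le(n!)^\sigma(R+|t|+|x|+n)^{a(n+1)}.
\end{equation}
In particular $p_a(u^L(t))\le e^{R+|t|}$, because $(1+B/(n+2))^{n+1}\le e^B$ for $B\ge0$.

For each $a$, condition \eqref{in} holds for some $R$. Thus $u^L$ is bounded in $\G$, and by the equation $u^L-\Pi_L\zeta$ is uniformly Lipschitz in time in every $p_\eta$. Bounded sets of $\G$ are precompact, so a subsequence converges in $C([t_0,0];\G)$ to a solution. This solution is unique by Lemma \ref{uniq} and inherits \eqref{uL}, which proves (ii).

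Finally, consider a convergent sequence of data with bounded H\"older seminorms. By \eqref{uL} the solutions are precompact in the same way. Every limit solves the limiting problem, so Lemma \ref{uniq} gives the continuous dependence. \qed

\section{Existence of invariant measures}

Extend $W$ to a two-sided Wiener process and let $\zeta=tf+W$. Define
$$
H_\eta=\sup\Big\{\frac{p_\eta(\zeta(t)-\zeta(t'))}{(1+|t|)^\eta|t-t'|^{1/3}}:\ t\le0,\ 0<t-t'\le1\Big\}.
$$

\begin{lemma}\label{noise}
For each $\eta>0$ there are $C,c>0$ such that $\mathrm P(H_\eta>y)\le Ce^{-cy^2}$ for all $y>0$ and $(f,\nu)\in\mathcal P_M$.
\end{lemma}

\begin{proof}
By \eqref{PM} we have $p_\eta(f)\le C$, so we may assume $f=0$. Also
$$\mathrm E\|\p^n(W(t)-W(t'))\|_{H^1(j,j+1)}^2\le2|t-t'|M^{2n+4}((n+1)!)^{2\sigma}.$$
For $i\ge0$ and $j\in\mathbb Z$, consider the $\frac13$-H\"older seminorm of $\p^nW$ on $[-i-2,-i]$ with values in $C([j,j+1])$. By Kolmogorov's criterion and the equivalence of Gaussian moments, its $L^q(\Omega)$ norm is at most $C\sqrt q\,M^{n+2}((n+1)!)^\sigma$ for $q\ge2$. Therefore
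$$
\mathrm EH_\eta^q\le\sum_{i,j,n}\Big(\frac{C\sqrt q\,M^{n+2}(n+1)^\sigma}{(1+i)^\eta(1+|j|+n)^{\eta(n+1)}}\Big)^q .
$$
Since $M^{n+2}(n+1)^\sigma\le C(1+n)^{\eta(n+1)/2}$, the sum is at most $(C\sqrt q)^q$ for $q\ge2+6/\eta$. Markov's inequality completes the proof.
\end{proof}

By Lemma \ref{noise} and Theorem \ref{t2}, almost surely \eqref{kdv} has a unique global solution for every $u_0\in\G$. The solution is a measurable function of $u_0$ and of the past increments of $W$, and it is continuous in $u_0$. Uniqueness and the independence of increments give the Markov property. Dominated convergence gives the Feller property.

The second condition in \eqref{in} holds for all $t_0$ if $H_{\eta/2}\le R^{\eta/2}$. Hence for $R\ge R_0$ and any random initial value at time $t_0$,
\begin{equation}\label{prob}
\mathrm P\big(\eqref{out}\text{ fails}\big)\le Ce^{-cR^\eta}+\mathrm P\big(p_\eta(u(t_0))>|t_0|^\eta\big).
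\end{equation}
The constants depend only on $a,\gamma,\sigma,M$.

\medskip
\noindent{\bf Proof of Theorem \ref{t3} (i).}
For any numbers $R_j$, the set
\begin{equation}\label{K}
\mathcal K=\{u\in\G:p_{1/j}(u)\le e^{R_j}\text{ for all }j\ge2\}
\end{equation}
is compact. We apply \eqref{prob} with $u(t_0)=0$ and $a=1/j$. It shows that the laws of the solution starting from zero form a tight family over all times. By the Krylov-Bogoliubov argument, every weak limit point of their time averages is invariant.

If $f$ is constant, these laws are translation invariant. If $f$ and $W$ are $L$-periodic, they are carried by $L$-periodic functions. Both properties follow from uniqueness and pass to weak limits. \qed

\section{Limiting behavior of invariant measures}

\noindent{\bf Proof of Theorem \ref{t3} (ii).}
Let $\mu\in\mathcal I(f,\nu)$, and let $u(t_0)$ have law $\mu$ and be independent of $W$. Then $u(0)$ has law $\mu$. The last term in \eqref{prob} tends to zero as $t_0\to-\infty$. Hence for $R\ge R_0$,
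\begin{equation}\label{mu}
\mu\big\{u:|\p^nu(x)|\le(n!)^\sigma(R+|x|+n)^{a(n+1)}\text{ for all }n,x\big\}\ge1-Ce^{-cR^\eta}.
\end{equation}
The constants do not depend on $\mu$ or on $(f,\nu)\in\mathcal P_M$, so the sets \eqref{K} give tightness. Taking $a=\frac12$ gives \eqref{tail} at $x=0$. A translate of $\mu$ is invariant for the translated force, and $\mathcal P_M$ is closed under translations. This proves \eqref{tail} for all $x$. \qed

\medskip
When $f$ and $W$ are $L$-periodic, the same proof applies to every invariant measure carried by $C^\infty(\T_L)$. Indeed, Proposition \ref{pg} involves only $\bar n$ derivatives of $u(t_0)$, so we may let first $t_0\to-\infty$ and then $\bar n\to\infty$. Such a measure therefore satisfies \eqref{mu} and belongs to $\mathcal I(f,\nu)$.

\medskip
\noindent{\bf Proof of Theorem \ref{t3} (iii).}
By (ii) and Prokhorov's theorem we may assume that $\mu_k\to\mu$ weakly. Fix $t_0<0$, and let $\pi_k$ and $\pi$ be the laws of the driving paths in $C([t_0,0];\G)$. The laws $\pi_k$ are tight by Lemma \ref{noise}. They are Gaussian, and their means and covariances converge pointwise. Hence $\pi_k\to\pi$ and $\mu_k\otimes\pi_k\to\mu\otimes\pi$ weakly.

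Let $\Psi(u_0,\zeta)$ be the value at time zero of the solution of \eqref{path}, and let $\phi\in C_b(\G)$. Given $\delta>0$, part (ii) and Lemma \ref{noise} provide a compact set of pairs $(u_0,\zeta)$ with two properties. It has mass at least $1-\delta$ for all these product measures, and each H\"older seminorm of $\zeta$ is bounded on it. By Theorem \ref{t2}, $\phi\circ\Psi$ is continuous on this set. We extend it by Tietze's theorem with the same bound, and let first $k\to\infty$ and then $\delta\to0$. This yields
$$
\int\phi\circ\Psi\,d(\mu\otimes\pi)=\lim_{k\to\infty}\int\phi\circ\Psi\,d(\mu_k\otimes\pi_k)=\lim_{k\to\infty}\int\phi\,d\mu_k=\int\phi\,d\mu .
$$
Thus $\mu\in\mathcal I(f,\nu)$.

Suppose finally that $\nu=0$. Then $H_{\eta/2}$ is bounded by a deterministic constant, so the set in \eqref{mu} has full measure for a fixed $R$. Applying this to all rational translates, we find a set $B$ of full measure that is closed in $\G$ and bounded in $C_b^\infty$. By invariance and continuity in time, $\mu$-almost every trajectory stays in $B$. By Lemma \ref{uniq} it is then the trajectory of Theorem \ref{t1}. Since $\mathcal A$ attracts $B$, every neighborhood of $\mathcal A$ in the local topology has full measure. As $\mathcal A$ is compact, $\mu(\mathcal A)=1$. \qed

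\end{document}
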